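# Lyapunov exponents without typicality: Hölder continuity and a sharp bunching threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duarte, Klein and Poletti proved that Lyapunov exponents are Hölder continuous near a typical fiber-bunched cocycle. We remove typicality. In every dimension, if a cocycle is fiber-bunched for half its Hölder exponent, then the top exponent is continuous there, and pointwise Hölder if it is simple. In dimension two, ordinary fiber bunching suffices. In every dimension at least three, the factor one half is sharp. In particular, the continuity theorem of Backes, Brown and Butler does not extend to dimension three.

## 1. Introduction

Let $(\Sigma,T)$ be a two-sided mixing subshift of finite type, and let $\mu$ be the equilibrium state of a Hölder potential. Fix $\vartheta\in(0,1)$ and $d\ge2$. A *cocycle* is a map $A:\Sigma\to \mathrm{GL}(d,\mathbb R)$ for which
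$$\|A\|_\vartheta=\|A\|_\infty+\sup\{\vartheta^{-n}\|A(x)-A(y)\|:\ n\ge0,\ x_i=y_i\text{ for }|i|\le n\}$$
is finite. Write $A^n(x)=A(T^{n-1}x)\cdots A(x)$, and let $L_1(A)\ge\dots\ge L_d(A)$ be the Lyapunov exponents. Put
$$\Lambda(A)=\lim_{n\to\infty}\sup_x\big(\|A^n(x)\|\,\|A^n(x)^{-1}\|\big)^{1/n}.$$
The cocycle is *fiber-bunched* if $\Lambda(A)\vartheta<1$. By Markov coding and passing to a power, this setting covers Hölder cocycles over transitive hyperbolic homeomorphisms. In the notation of [DKP], $\vartheta=2^{-\alpha}$.

### Previous results

- Duarte, Klein and Poletti [DKP] proved that all exponents are Hölder continuous near a fiber-bunched cocycle that is *typical*, meaning that it satisfies the pinching and twisting conditions of [BoV].
- For $d=2$, Backes, Brown and Butler [BBB] proved continuity, with no modulus, at every fiber-bunched cocycle. Continuity can fail without fiber bunching [BV, Bu]. The modulus near a diagonal cocycle is asked for in [BP, Problem 9].
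- For i.i.d. products, Avila, Eskin and Viana [AEV] proved continuity in every dimension. Pointwise Hölder continuity of a simple top exponent was proved by Tall and Viana [TV] for $d=2$, extended in [BSTV], and proved in general by Barrientos [Ba]. These results also allow the law to vary.
- For locally constant cocycles over Markov chains, the reducible case has been treated in dimension two [MV, Ta].

To my knowledge, no general continuity theorem covering reducible cocycles in dimension $d\ge3$ was known beyond the i.i.d. case, and no fiber-bunched discontinuity point was known.

### New results

**Theorem A.** *Suppose that $\Lambda(A)^2\vartheta<1$, or that $d=2$ and $\Lambda(A)\vartheta<1$. Fix $R\ge\|A\|_\vartheta$ and consider cocycles $B$ with $\|B\|_\vartheta\le R$.*

1. *$L_1(B)\to L_1(A)$ as $\|B-A\|_\infty\to0$.*
2. *If $L_1(A)>L_2(A)$, there are $C,\theta>0$ such that, whenever $\|B-A\|_\infty$ is small,*
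$$|L_1(B)-L_1(A)|\le C\|B-A\|_\infty^\theta .$$

Since $\Lambda(\wedge^kA)\le\Lambda(A)^{\min(k,d-k)}$, exterior powers give the following.

**Corollary.** *If $\Lambda(A)^{2\lfloor d/2\rfloor}\vartheta<1$, then (1) holds for every exponent and the estimate in (2) holds for every simple exponent of $A$.*

For cocycles depending on a fixed finite set of coordinates, $\vartheta$ can be taken arbitrarily small. The Corollary then applies to every $A$, in every dimension and over every Gibbs measure.

The bunching condition in Theorem A is sharp.

**Theorem B.** *Let $d\ge3$ and $\Lambda>\vartheta^{-1/2}$. There are a Bernoulli measure on $\{0,1\}^{\mathbb Z}$, a diagonal cocycle $A$ depending only on $x_0$ with simple spectrum and $\Lambda(A)=\Lambda$, and locally constant cocycles $B_n$, such that*
$$\|B_n-A\|_\vartheta\to0\qquad\text{and}\qquad\limsup_n L_1(B_n)<L_1(A).$$

For $\vartheta^{-1/2}<\Lambda<\vartheta^{-1}$ these are fiber-bunched discontinuity points.

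The method also gives the two-point estimate of [DKP] under weaker hypotheses. Let
$$F(y)=\{v:\ \limsup_n \tfrac1n\log|A^n(y)v|<L_1(A)\}.$$
On each local unstable set $\ell$ there are a conditional measure $\mu_\ell$ and holonomies $U_{z,y}$ (see §2). Call $A$ *quasi-irreducible* if there are no $\ell$, $z\in\ell$ and $v\ne0$ with $U_{z,y}v\in F(y)$ for $\mu_\ell$-a.e. $y$.

**Theorem C.** *Suppose that $A$ is fiber-bunched, $L_k(A)>L_{k+1}(A)$, and $\wedge^kA$ is quasi-irreducible. For every $R$, the sum $L_1+\dots+L_k$ is Hölder for $\|\cdot\|_\infty$ on a uniform neighborhood of $A$ in $\{\|B\|_\vartheta\le R\}$.*

Typical cocycles satisfy these hypotheses for every $k$, by [BoV] and [DKP, Proposition 6.3]. So Theorem C contains the main theorem of [DKP]. A bound $R$ is implicit there, and cannot be omitted because of the Bochi–Mañé theorem [Bo].

The estimate in Theorem A compares $B$ with the fixed cocycle $A$; we do not claim a two-point estimate in that generality. We also leave open the borderline case $\Lambda(A)^2\vartheta=1$, and the sharp threshold for intermediate exponents when $d\ge4$.

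### Method

As in Furstenberg and Kifer [FK], the obstruction to continuity is a slow invariant subbundle, the *equator*. From [AEV] we take the induction on the dimension of subspaces near the equator, and the idea that two such subspaces repel each other. We replace their Margulis functions and couplings by a comparison with a subspace of nearly maximal escape time (§4). Dependence on the past is handled by a class of subspace fields whose regularity is measured at half time (§3). This is where the factor one half enters.

The counterexample uses a rare word to destroy the top direction, as in [Bo, BV]. The new step is a Wiener–Hopf type factorization that makes the cancellation exact.

## 2. Preliminaries

The letters $C,c$ denote positive constants that may change from line to line.

### Leaves and measures

Write $x\sim_ky$ if $x_i=y_i$ for all $i\le k$. A *leaf* $\ell$ is a $\sim_0$-class, and its *symbol* is $x_0$. An *$m$-cylinder* is a $\sim_m$-class $Z\subset\ell$; then $T^mZ$ is a leaf. We identify leaves with the same symbol by the map $y\mapsto y'$ that keeps the coordinates $i\ge0$.

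By the theory of Gibbs measures [Bow], there is a Hölder function $g>0$, depending only on coordinates $i\le0$, such that
$$\mu_\ell(Z)=\prod_{i=1}^m g(T^iy)\qquad(y\in Z)$$
defines probabilities on all leaves that disintegrate $\mu$. Given $y\in Z$, the point $T^my$ has law $\mu_{T^mZ}$.

For leaves with the same symbol, $\log(d\mu_{\ell'}/d\mu_\ell)$ is uniformly bounded and uniformly Hölder. Hence a $\mu$-almost sure property that depends only on coordinates $i\ge0$ holds almost surely on every leaf.

**Lemma 1.** *There are $c>0$ and, for each symbol $a$, a family $\mathcal M_a$ of probabilities on the identified leaves with symbol $a$, containing their measures $\mu_\ell$, such that the following hold.*

*(a) Any $\nu,\nu'\in\mathcal M_a$ satisfy $\nu\ge c\nu'$.*

*(b) Let $\nu\in\mathcal M_a$, let $Z$ be an $m$-cylinder ending in the symbol $b$ with $m\ge1$, and let $\nu_Z$ be the law of $T^my$ given $Z$. Then $\nu_Z\in\mathcal M_b$. For every leaf $\ell$ with symbol $b$, we have $\nu_Z=c\mu_\ell+(1-c)\nu'$ for some $\nu'\in\mathcal M_b$.*

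*Proof.* This is the standard cone argument. Fix a leaf $\ell_a$ for each symbol. Let $\mathcal M_a(D)$ consist of the probabilities $f\mu_{\ell_a}$ with $0<f(y)\le e^{D\omega^k}f(z)$ whenever $y\sim_kz$, $k\ge0$. For suitable $\omega<1$ and $D_0$, every $\mu_\ell$ with symbol $a$ lies in $\mathcal M_a(D_0)$.

Conditioning on one symbol and shifting maps $\mathcal M_a(D)$ into $\mathcal M_b(D')$, where $D'=\omega D+D_0$. Choose $D$ so that $D'<D$, and set $\mathcal M_a=\mathcal M_a(D)$. All densities lie in $[e^{-D},e^D]$, which gives (a).

If $f,f'$ are densities of measures in $\mathcal M_b(D')$ and $y\sim_kz$, then
$$e^{D\omega^k}f(z)-f(y)\ge(D-D')e^{-D}\omega^k,\qquad e^{D\omega^k}f'(z)-f'(y)\le2De^{2D}\omega^k.$$
So for small $c$, the function $(f-cf')/(1-c)$ is the density of a measure in $\mathcal M_b$. ∎

### Normalization and holonomies

Replace $T$ by a high power $T^N$, recoded by the blocks $x_{-N+1}\dots x_0$. Replace $\vartheta$ by $\vartheta^N$, and each $B$ by $B^N/\big((1+\delta)\|A^N(\cdot)\|\big)$ with $\delta>0$ small. This changes all exponents by one affine map.

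We may therefore assume throughout §§2–5 that $A$ and all nearby $B$ satisfy
$$\|B(x)\|\le1,\qquad\|B(x)^{-1}\|\le\Lambda,\qquad\|B\|_\vartheta\le R,$$
where $\Lambda\vartheta<1$, and $\Lambda^2\vartheta<1$ in the main case of Theorem A. Put $L=L_1(A)\le0$ and $\epsilon=\|B-A\|_\infty$. Then $\|B^n-A^n\|_\infty\le n\epsilon$.

The stable and unstable holonomies are
$$H^B_{x,y}=\lim_n B^n(y)^{-1}B^n(x),\qquad U^B_{x,y}=\lim_nB^n(T^{-n}y)B^n(T^{-n}x)^{-1}.$$
The first is defined when $x_i=y_i$ for $i\ge-k$, and the second when $x\sim_ky$, where $k\ge0$. In both limits, consecutive terms differ by at most $C\vartheta^k(\Lambda\vartheta)^n$. So both holonomies are within $C\vartheta^k$ of the identity.

Each family composes in the usual way and is equivariant. For example, $B(y)H^B_{x,y}=H^B_{Tx,Ty}B(x)$. Truncating the limits at a small multiple of $\log(1/\epsilon)$ gives, for some $\beta>0$,
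$$\|H^B-H^A\|+\|U^B-U^A\|\le C\epsilon^\beta. \tag{2.1}$$
We write $U=U^A$.

### Large deviations

An *equator* is a continuous subbundle $E$, possibly zero, that is invariant under $A$, $H^A$ and $U$, and such that for every leaf $\ell$ and every $z\in\ell$,
$$v\in E(z)\iff U_{z,y}v\in F(y)\ \text{ for $\mu_\ell$-a.e. }y.$$
Then $L_1(A|_E)<L$. Quasi-irreducibility says that $E=0$ is an equator. We write $\pi$ for the orthogonal projection onto $E^\perp$ in the relevant fiber.

**Lemma 2.** *Let $E$ be an equator and let $\eta>0$. For every leaf $\ell$, $z\in\ell$, $v\in\mathbb R^d$ and $N\ge1$, the following hold for $y$ outside a set of $\mu_\ell$-measure at most $Ce^{-cN}$:*
$$\|A^N(y)\|\le e^{(L+\eta)N},\qquad \|\wedge^2A^N(y)\|\le e^{(L+L_2(A)+\eta)N},$$
$$\|A^N(y)|_E\|\le e^{(L_1(A|_E)+\eta)N},\qquad|\pi A^N(y)U_{z,y}v|\ge e^{(L-\eta)N}|\pi v|.$$
*If $E=0$, this remains true with $B,U^B$ in place of $A,U$ on the left sides, uniformly for small $\epsilon$.*

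*Proof.* Choose $m$ with $\frac1m\int\log\|A^m\|\,d\mu<L+\eta/2$. By subadditivity,
$$\log\|A^N(y)\|\le C+\frac1m\sum_{i<N}\log\|A^m(T^iy)\|.$$
The classical exponential large deviation bound for Birkhoff sums (see [DKP, Theorem 5.1]) gives the first estimate for $\mu$. Stable holonomies are bounded, so the estimate transfers to every leaf. The other two upper bounds are proved in the same way. When $E=0$, the same $m$ works for nearby $B$.

For the lower bound we follow [FK]. In each leaf choose a point $z(\ell)$ whose future depends only on the symbol of $\ell$. Consider the compact space of pairs consisting of a leaf $\ell$ and a line in $\mathbb R^d/E(z(\ell))$. Define a Markov chain on it as follows: choose $y$ with law $\mu_\ell$, pass to the leaf $\ell_1$ of $Ty$, and move the line by
$$U_{Ty,z(\ell_1)}\,A(y)\,U_{z(\ell),y}.$$
This map depends only on $\ell_1$, and continuously, so the chain is Feller. Its $N$-step expansion equals $|\pi A^N(y)U_{z(\ell),y}v|/|\pi v|$ up to a bounded factor.

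By Oseledets' theorem, for a.e. $y$ and every $v\notin F(y)$, the distance from $A^N(y)v$ to $F(T^Ny)$ grows at rate $L$. Since $E\subset F$ almost everywhere, $\frac1N\log|\pi A^N(y)v|\to L$. This last property is invariant under stable holonomy, so it holds almost everywhere on every leaf.

By the definition of an equator, from every initial state the chain therefore has growth rate $L$ with positive probability. By Birkhoff's theorem, every ergodic stationary measure has mean log-expansion $L$. Hence so does every stationary measure. By compactness, the expected $m$-step log-expansion divided by $m$ tends to $L$, uniformly in the initial state.

Fix $m$ for which this quantity exceeds $L-\eta/2$ everywhere, and apply Azuma's inequality to blocks of length $m$. If $E=0$, the strict inequality persists for nearby $B$ by (2.1). ∎

This proof used bunching only to obtain holonomies. It therefore applies also to exterior powers of fiber-bunched cocycles.

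## 3. Regular fields and the equator

In §§3–4 we assume $\zeta:=\Lambda\vartheta^{1/2}<1$. The changes needed for $d=2$ are given at the end of §5.

Fix $B$. For a map $S:\ell\to\mathrm{Hom}(\mathbb R^r,\mathbb R^d)$, put $S_k(y)=B^k(y)S(y)$. Call $S$ a *$K$-frame* if
$$|\xi|\le|S(y)\xi|\le K|\xi|,\qquad \|S_k(y)-S_k(z)\|\le K\vartheta^k\quad\text{whenever }y\sim_{2k}z. \tag{3.1}$$
The field of subspaces $W(y)=S(y)\mathbb R^r$ is then a *$K$-regular $r$-field*.

Frames are continuous, since (3.1) gives $\|S(y)-S(z)\|\le CK(\Lambda\vartheta)^k$ for $y\sim_{2k}z$. For a unit vector $v$, equivariance shows that $y\mapsto U^B_{z,y}v$ spans a $C$-regular line field.

We use two operations on fields.

- The *$m$-th image* of $W$ on an $m$-cylinder $Z$ is the field $T^my\mapsto B^m(y)W(y)$ on $T^mZ$.
- The *slide* of $W$ to a leaf with the same symbol is the field $y'\mapsto H^B_{y,y'}W(y)$.

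A slide of a slide is a slide. An image of a slide is a slide of the corresponding image.

**Lemma 3.** *There are $C,K_0$ such that the following hold for every field $W$ with a $K$-frame $S$.*

*(a) $\Lambda^mS_m$ gives a $C\Lambda^mK$-frame of each $m$-th image.*

*(b) Every slide of $W$ is $CK$-regular.*

*(c) If $CK\zeta^m\le1$, each $m$-th image has a $K_0$-frame $\tilde S$ with $\|\tilde S(y)-U^B_{z,y}\tilde S(z)\|\le CK\zeta^m$ for all $y,z$.*

*Parts (a) and (c) need (3.1) only on the cylinder in question.*

*Proof.* Let $h=\lfloor m/2\rfloor$, and let $y,z$ lie in an $m$-cylinder $Z$. By equivariance,
$$S_m(y)-U^B_{T^mz,T^my}S_m(z)=B^{m-h}(T^hy)\big(S_h(y)-U^B_{T^hz,T^hy}S_h(z)\big). \tag{3.2}$$
The right side has norm at most $CK\vartheta^h$. If $y\sim_{m+2k}z$ and $G$ is any $r\times r$ matrix, telescoping gives
$$\|(S_{m+k}(y)-S_{m+k}(z))G\|\le\|(S_{h+k}(y)-S_{h+k}(z))G\|+\sum_{i=h+k}^{m+k-1}R\vartheta^{m+2k-i}\|S_i(z)G\|. \tag{3.3}$$
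The first term on the right is at most $K\vartheta^{h+k}\|G\|$. Taking $G=\Lambda^mI$ proves (a).

For (c), fix $z_0\in Z$ and choose $G$ so that $S_m(z_0)G$ is an isometric embedding. Then $\|G\|\le\Lambda^m$, so (3.2) multiplied by $G$ has norm at most $CK\zeta^m$. When this is small, the singular values of $S_m(y)G$ lie in a fixed interval $[1/C_1,C_1]$ for all $y\in Z$.

It follows that $\|S_i(z)G\|\le C_1\Lambda^{\max(m-i,0)}$, so the right side of (3.3) is at most $C\vartheta^k$. Take $\tilde S(T^my)=C_1S_m(y)G$.

For (b), put $S'(y')=H^B_{y,y'}S(y)$. Then $S'_k(y')=H^B_{T^ky,T^ky'}S_k(y)$ is within $CK\vartheta^k$ of $S_k(y)$. So a constant multiple of $S'$ is a $CK$-frame. ∎

**Lemma 4.** *$A$ has an equator.*

*Proof.* Take $B=A$. Call a regular field *slow* if $W(y)\subset F(y)$ almost everywhere. Images and slides of slow fields are slow. If there is no nonzero slow field, then $E=0$ is an equator.

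Otherwise let $e$ be the largest dimension of a slow field. By taking images and slides, we find a slow $e$-field $E_\ell$ on every leaf.

The field $E_\ell$ contains every slow field on $\ell$. If it did not, we could adjoin to its frame a column of the other frame. After rescaling, this would satisfy (3.1) on some cylinder, and Lemma 3(a) would give a slow $(e+1)$-field.

Thus the $E_\ell$ are unique, and they form a bundle $E$ invariant under $A$ and $H^A$. They are uniformly regular, being slides of finitely many fields. Each is an $m$-th image for every $m$, so Lemma 3(c) shows that $E$ is $U$-invariant. Invariance under both holonomies implies continuity.

Finally, if $v\in E(z)$ then $U_{z,y}v\in E(y)\subset F(y)$ almost everywhere. The converse holds because $E$ contains every slow line field. ∎

Since $E$ is invariant, the holonomies of $A$ change $|\pi v|$ by a bounded factor, and $|\pi A^mv|\ge\Lambda^{-m}|\pi v|$.

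## 4. Escape from the equator

Choose $\lambda>0$ with $L_1(A|_E)<L-\lambda$. If $L_2(A)<L$, require also that $L_2(A)<L-\lambda$. Fix $0<\eta\le\lambda/20$. We cut time into blocks of length $n$, and put $\rho=e^{-3\eta n}$.

A statement holds *eventually* if, for some $C$, it holds whenever $n\ge C$ and $\epsilon\le e^{-Cn}$. Constants may depend on $\eta$ and on the parameters $Q,Q',J,j$ in a statement. They never depend on $n$, $B$, the leaf or the field.

Put $\Delta_W(y)=\max\{|\pi p|:p\in W(y),\ |p|=1\}$. For $Q>0$, a field $W$ is called:

- *high* if $\Delta_{W'}\ge\rho$ everywhere for every slide $W'$ of $W$, and *low* otherwise;
- *$Q$-flat* if $W$ and each of its images has a $K_0$-frame with $\|S(y)-U_{z,y}S(z)\|\le e^{-Qn}$ for all $y,z$;
- *$Q$-visible* if it has an $e^{Qn}$-frame $S$ and there is a unit vector $\xi$ with $|\pi S(y)\xi|\ge e^{-Qn}$ for all $y$.

Choose $y\in\ell$ with law $\mu_\ell$, and let $W_t$ be the $tn$-th image of $W$ on the cylinder containing $y$. This is a Markov chain for the filtration generated by $y_1,\dots,y_{tn}$. Define
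$$\tau(W)=\min\{t\ge0:W_t\text{ is high}\}.$$
As a function of the future coordinates, $\tau(W)$ is unchanged by slides.

The following facts hold eventually.

**(F1)** Given $Q,Q'$, there is $J$ such that $W_J$ is $Q'$-flat for every $e^{Qn}$-regular $W$. This follows from Lemma 3(c) and (2.1).

**(F2)** Given $Q,J$, there is $Q'$ such that $W_J$ is $Q'$-visible for every $Q$-visible $W$. This follows from Lemma 3(a) with $m=Jn$, since
$$|\pi\Lambda^mS_m\xi|\ge|\pi S\xi|-\Lambda^m m\epsilon\, e^{Qn}.$$

**(F3)** If $W$ is $Q$-flat and $W'$ is a slide of it, then for all $y'$ and $z$,
$$\Delta_{W'}(y')\le C\Delta_W(z)+Ce^{-Qn},\qquad\Delta_W(z)\le C\Delta_{W'}(y')+Ce^{-Qn}.$$
Indeed, $H^B_{y,y'}S(y)$ is within $Ce^{-Qn}$ of $H^A_{y,y'}U_{z,y}S(z)$. In particular, if $Q\ge3\eta$, a low $Q$-flat field has $\Delta_W\le C\rho$ everywhere.

**Lemma 5.** *Let $j\ge1$, $N=jn$ and $Q_j=j(|L|+2\lambda)$. There is $c_j>0$ such that the following holds eventually. Let $W$ be $Q_j$-flat, with frame $S$ as in that definition. Fix $z\in\ell$ and a unit vector $\xi$, and put $p=S(z)\xi$ and $q=B^N(y)S(y)\xi$. With probability at least $1-e^{-c_jn}$,*
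$$|q|\le Ce^{(L-\lambda)N}+Ce^{2\eta n}|\pi q|. \tag{4.1}$$
*On the same event, if $|\pi p|\ge e^{-\lambda N+2\eta n}$, then*
$$|\pi q|\ge\tfrac12e^{LN-\eta n}|\pi p|,\qquad|q|\le Ce^{2\eta n}|\pi q|,\qquad W_j\text{ is high}. \tag{4.2}$$

*Proof.* Put $\tilde q=A^N(y)U_{z,y}p$. Eventually $|q-\tilde q|\le2e^{(L-2\lambda)N}$. Split $U_{z,y}p$ along $E\oplus E^\perp$ and apply Lemma 2 with a sufficiently small tolerance. With the stated probability,
$$|\pi\tilde q|\ge e^{LN-\eta n}|\pi p|,\qquad|\tilde q|\le Ce^{(L-\lambda)N}+Ce^{LN+\eta n}|\pi p|.$$
These give (4.1) and the two inequalities in (4.2). The second of those gives $\Delta_{W_j}(T^Ny)\ge e^{-2\eta n}/C$, so $W_j$ is high by (F3). ∎

Since $|S(z)\xi|\ge1$, we can always choose $\xi$ with $|\pi p|\ge\Delta_W(z)$. So a high $Q_1$-flat field is still high after one block with probability at least $1-e^{-c_1n}$. Such a field is also $\lambda$-visible, because $|\pi S(y)\xi|\ge\rho/C-e^{-Q_1n}$ for all $y$.

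The next proposition is the main step.

**Proposition 6.** *Given $1\le r\le d$ and $Q>0$, there is $C$ such that eventually every $Q$-visible $r$-field $W$ satisfies*
$$\mathbb E\,\tau(W)\le C, \tag{4.3}$$
*and, for every bounded stopping time $\sigma$,*
$$\mathbb E\,\#\{t<\sigma:W_t\text{ is low}\}\le C+e^{-c_1n/2}\,\mathbb E\sigma. \tag{4.4}$$

*Proof.* We first show that, for a given $r$, (4.3) for all $Q$ implies (4.4) for all $Q$. By (F1), choose $J$ so that $W_J$ is $Q_1$-flat. The number of low times before $\sigma$ is at most
$$J+\tau(W_J)+\sum_{J\le t<\sigma}\mathbf 1\{W_t\text{ high},\ W_{t+1}\text{ low}\}\,\tau(W_{t+1}).$$
By (F2) and (4.3), $\mathbb E\tau(W_J)\le C$. If $t\ge J$ and $W_t$ is high, then $W_{t+1}$ is low with conditional probability at most $e^{-c_1n}$. Moreover, $W_{t+1}$ is then $Q'$-visible for a fixed $Q'$. So the sum has expectation at most $Ce^{-c_1n}\mathbb E\sigma$, and (4.4) follows.

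We now prove (4.3) by downward induction on $r$. If $r<d$, we may use (4.4) in dimension $r+1$. Let $W$ be a $Q$-visible $r$-field on $\ell$. Choose $j$ with $\lambda j-2\eta\ge3Q$; then $Q_j\ge3Q$.

Fix $0<\gamma<1$. No constant below depends on $\gamma$. For a field $V$ on a leaf with symbol $a$, and for $\nu\in\mathcal M_a$, put
$$u(V,\nu)=\int\sum_{t<\tau(V)}\gamma^t\,d\nu.$$
Write $u(V)$ when $\nu$ is the measure of the leaf of $V$. It suffices to prove $u(W)\le C$ and then let $\gamma\to1$.

Let $M$ be the supremum of $u(V,\nu)$ over all $Q_j$-flat $r$-fields $V$ and all such $\nu$. It is finite because $\gamma<1$. If $V_Z$ denotes the image on an $sn$-cylinder $Z$, then
$$u(V,\nu)\le s+\sum_Z\nu(Z)\,u(V_Z,\nu_Z). \tag{4.5}$$
Together with (F1), this gives
$$u(W_t)\le M+C\qquad\text{for all }t\ge0. \tag{4.6}$$

*Step 1: a near-maximizer for $\mu_\ell$.* Take a pair in the definition of $M$ with $u(V^0,\nu)\ge M-1$. By (4.5) with $s=1$,
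$$\sum_Z\nu(Z)\big(M-u(V^0_Z,\nu_Z)\big)\le2,$$
and all terms are nonnegative. By mixing and Lemma 1(a), the cylinders ending in the symbol of $\ell$ have total mass bounded below. So for one of them, the $Q_j$-flat field $V=V^0_Z$ satisfies $u(V,\nu_Z)\ge M-C$.

Lemma 1(b) gives $u(V,\nu_Z)\le c\,u(V,\mu_\ell)+(1-c)M$. Hence
$$u(V,\mu_\ell)\ge M-C.$$

Suppose that $\sup\Delta_V\ge e^{-3Qn}$. By Lemmas 5 and 1(a), $V_j$ is high with $\mu_\ell$-probability at least $1/2$. Then (4.5) gives $M-C\le j+M/2$. So $M$ is bounded, and (4.6) finishes the proof. This case always occurs when $r=d$, which starts the induction.

Otherwise, let $W'$ be the slide of $V$ to $\ell$. It is $C$-regular. By (F3) and the invariance of $\tau$ under slides,
$$\Delta_{W'}\le Ce^{-3Qn},\qquad u(W')\ge M-C,\qquad u(W'_t)\le M\ \text{ for all }t. \tag{4.7}$$

*Step 2: one of $W,W'$ escapes quickly.* Let $\sigma_0=\min(\tau(W),\tau(W'))$. We claim that $\mathbb E\sigma_0\le C$.

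Let $v=S\xi$ be as in the definition of visibility, and let $X$ be the line field it spans. By (4.7),
$$\operatorname{dist}(v,W')\ge|\pi v|-\Delta_{W'}|v|\ge\tfrac12e^{-Qn}.$$
If $S'$ is a $C$-frame of $W'$, it follows that $5e^{2Qn}(v,S')$ is an $e^{4Qn}$-frame. So $Y=X\oplus W'$ is a $4Q$-visible $(r+1)$-field. Put
$$D_t=\log\frac{\operatorname{dist}\big(B^{tn}(y)v(y),\,B^{tn}(y)W'(y)\big)}{|B^{tn}(y)v(y)|}.$$
Then
$$D_t\le0,\qquad D_0\ge-2Qn-\log2,\qquad D_{t+1}-D_t\ge-n\log\Lambda.$$

Choose $J$ so that $X_t,Y_t,W_t,W'_t$ are $Q_1$-flat for $t\ge J$. Suppose that $t\ge J$ and $Y_t$ is high. Apply Lemma 5 with $j=1$ to $X_t$, and to $Y_t$ with $|\pi p|\ge\rho$. Call the resulting vectors $q_X$ and $q_Y$. The exceptional events have total conditional probability at most $2e^{-c_1n}$.

Assume that they do not occur and that $t+1<\sigma_0$. Then $\Delta_{W_{t+1}}$ and $\Delta_{W'_{t+1}}$ are at most $C\rho$. Since $q_X\in W_{t+1}$, we have $|\pi q_X|\le C\rho|q_X|$, and (4.1) gives
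$$|q_X|\le Ce^{(L-\lambda)n}.$$
On the other hand, (4.2) gives
$$\operatorname{dist}(q_Y,W'_{t+1})\ge|\pi q_Y|-C\rho|q_Y|\ge\tfrac12|\pi q_Y|\ge\tfrac14e^{(L-4\eta)n}.$$
Now $D_{t+1}-D_t$ is the log-expansion of the block on the one-dimensional quotient $Y_t/W'_t$, minus its log-expansion on $X_t$. Therefore
$$D_{t+1}-D_t\ge(\lambda-4\eta)n-C\ge\lambda n/2. \tag{4.8}$$

For an integer $s$, let $\sigma=\min(\sigma_0,s)$, and let $\mathcal N$ count the times $t<\sigma$ at which (4.8) fails. By (4.4) for $Y$,
$$\mathbb E\mathcal N\le C+3e^{-c_1n/2}\,\mathbb E\sigma.$$
Summing the increments of $D_t$ gives
$$0\ge\mathbb ED_\sigma\ge-2Qn-\log2+\frac{\lambda n}2\,\mathbb E\sigma-n\Big(\frac\lambda2+\log\Lambda\Big)\mathbb E\mathcal N.$$
So eventually $\mathbb E\sigma\le C$, uniformly in $s$. This proves the claim.

*Step 3: comparison.* At time $\sigma_0$ one of the two fields is high, and $u$ vanishes on it. By the strong Markov property, (4.6) and (4.7),
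$$u(W)+u(W')\le2\,\mathbb E\sigma_0+\mathbb E\big[u(W_{\sigma_0})+u(W'_{\sigma_0})\big]\le M+C.$$
Since $u(W')\ge M-C$, the number $M$ cancels and $u(W)\le C$. ∎

## 5. Proofs of Theorems A and C

Fix a leaf $\ell$, a point $z\in\ell$, and a basis of unit vectors $v^1,\dots,v^d$, none of which lies in $E(z)$. Put $v^i_B(y)=U^B_{z,y}v^i$. Then $\|B^N(y)\|$ is comparable to $\max_i|B^N(y)v^i_B(y)|$. Also, since stable holonomies are bounded, $\frac1N\mathbb E\log\|B^N\|\to L_1(B)$ on this leaf.

Fix $i$. Let $\hat v_t$ be the unit vector in the direction of $B^{tn}(y)v^i_B(y)$, and put $G_t=B^n(T^{tn}y)$. Call $t$ *good for $B$* if
$$|G_t\hat v_t|\ge e^{(L-5\eta)n}.$$
The line field spanned by $v^i_B$ is eventually $1$-visible. By (4.4), (F1) and (4.2), eventually
$$\mathbb E\,\#\{t<s:\ t\text{ is not good}\}\le C+Ce^{-cn}s\qquad\text{for all }s. \tag{5.1}$$

**Proof of Theorem A(1).** Every block has $|G_t\hat v_t|\ge\Lambda^{-n}$. So (5.1) gives, eventually,
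$$L_1(B)\ge L-5\eta-Ce^{-cn}.$$
Let $\epsilon\to0$, then $n\to\infty$, then $\eta\to0$. This proves lower semicontinuity. Upper semicontinuity follows from $L_1(B)=\inf_N\frac1N\int\log\|B^N\|\,d\mu$.

**Proof of Theorem A(2).** Put $B'=A$, and define $\hat v'_t$ and $G'_t$ for $B'$ as above. Now call $t$ *good* if it is good for both cocycles and
$$\|G'_t\|\le e^{(L+\eta)n},\qquad\|\wedge^2G'_t\|\le e^{(2L-\lambda)n}.$$
By Lemma 2, (5.1) still holds. If $\|B-B'\|_\infty\le e^{-C_0n}$ with $C_0$ large, then $\|G_t-G'_t\|\le e^{(2L-\lambda)n}$.

If $t-1$ is good, then
$$|\hat v_t\wedge\hat v'_t|\le\frac{\|\wedge^2G'_{t-1}\|+\|G_{t-1}-G'_{t-1}\|}{e^{2(L-5\eta)n}}\le2e^{(10\eta-\lambda)n}.$$
So $\hat v_t$ is within $4e^{(10\eta-\lambda)n}$ of $\pm\hat v'_t$. If $t$ is also good, it follows that
$$\big|\log|G_t\hat v_t|-\log|G'_t\hat v'_t|\big|\le5e^{(16\eta-\lambda)n}\le5e^{-4\eta n}.$$
For every other $t$, this difference is at most $n\log\Lambda$. Summing over $t$ and using (5.1),
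$$\limsup_{s\to\infty}\frac1{sn}\,\mathbb E\,\Big|\log|B^{sn}v^i_B|-\log|(B')^{sn}v^i_{B'}|\Big|\le Ce^{-cn}.$$
This holds for each $i$, so $|L_1(B)-L_1(B')|\le Ce^{-cn}$. Taking $n=\lfloor C_0^{-1}\log(1/\|B-B'\|_\infty)\rfloor$, with $C_0$ large enough, gives the Hölder estimate.

**The case $d=2$, $\Lambda\vartheta<1$.** For line fields, replace the second condition in (3.1) by the relative one
$$|S_k(y)-S_k(z)|\le K\vartheta^k|S_k(z)|\qquad(y\sim_{2k}z).$$
Frames are still continuous, and $U^B_{z,y}v$ still spans a $C$-regular field.

Lemma 3 now holds with $\zeta=(\Lambda\vartheta)^{1/2}$. To see this, use $|S_i(z)|\le\Lambda^{i'-i}|S_{i'}(z)|$ for $i\le i'$. It bounds (3.2) by $CK\zeta^m|S_m(z)|$. With $G=1$, it bounds (3.3) by $C(K\zeta^m+1)\vartheta^k|S_{m+k}(z)|$. These two bounds give (a) and (c). Part (b) follows from $|S'_k(y')-S_k(y)|\le C\vartheta^k|S_k(y)|$.

We adjoined a column to a frame in only two places.

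- In Lemma 4, two distinct slow line fields would give $F=\mathbb R^2$ on a set of positive measure, which is impossible.
- In Proposition 6 with $r=1$, we have $Y=\mathbb R^2$. This field is always high, so (4.4) is trivial for it. Lemma 5 applies to it with $S(y)=CU_{z,y}$, because that proof uses only the norm bounds and the flatness inequality.

The rest of the proof is unchanged. ∎

**Proof of Theorem C.** Work with the $k$-th exterior powers and their holonomies. Then $E=0$ and the top exponent is simple.

The images of the line field spanned by $v^i_B$ are $U^B$-invariant. So the last assertion of Lemma 2 gives (5.1) directly, in the second sense of "good". It does so for all large $n$ and all $B,B'$ in one fixed neighborhood of $A$.

The comparison in the proof of Theorem A(2) used only (5.1) and $\|B-B'\|_\infty\le e^{-C_0n}$. It therefore gives the Hölder estimate for all pairs in this neighborhood. ∎

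## 6. Proof of Theorem B

The notation in this section is independent of §§2–5. First let $d=3$. Since $\Lambda>\vartheta^{-1/2}$, we can choose $\eta>0$ so small that
$$b=e^{-3\eta},\qquad\theta=\Lambda^{-1}e^{3\eta},\qquad\omega=\vartheta^{-1/2}e^{2\eta}$$
satisfy $b>\Lambda^{-1/2}$ and $\theta\omega<1$. Let the symbol $1$ have probability $p\in(0,1/3]$, where $p\log\Lambda<\eta/600$. Define
$$A(x)=\operatorname{diag}(1,a(x_0),b),\qquad a(0)=\Lambda^{-1},\quad a(1)=\Lambda^{1/2}.$$
Then $\Lambda(A)=\Lambda$, and the exponents are $0>\log b>-(1-3p/2)\log\Lambda$.

Below, $n$ is large and constants do not depend on $n$. Put
$$m=\lceil\sqrt n\rceil,\qquad N=\lfloor p^{-n}/100\rfloor,\qquad\kappa=\vartheta^{3n},\qquad\delta=\Lambda^{-n/4}\sqrt{1+\kappa^2b^n}.$$

### Step 1: a planar perturbation

Let $\alpha$ and $\beta$ be the indicators of $\{x_{-1}\dots x_{m-1}=01^m\}$ and $\{x_{-m+1}\dots x_1=1^m0\}$. They mark the first and last positions of long runs of ones. Define
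$$P(x)=\begin{pmatrix}1&\delta\beta(x)\\0&1\end{pmatrix}\begin{pmatrix}1&0\\0&a(x_0)\end{pmatrix}\begin{pmatrix}1&0\\-\delta\alpha(x)&1\end{pmatrix}.$$
Then $\|(P\oplus b)-A\|_\vartheta\le C\delta\vartheta^{-m}\to0$.

If $L_1(P)\not\to0$, then by upper semicontinuity a subsequence of the cocycles $P\oplus b$ already proves the theorem. So assume that $L_1(P)\to0$.

Let $\Omega=\{x_{-1}\dots x_n=01^n0\}$. On $\Omega$, the product $P^n$ is a constant matrix $\Gamma$, with
$$\Gamma_{11}=1-\delta^2\Lambda^{n/2}=-\kappa^2b^n,\qquad\|\Gamma\|\le e^{Cn}.$$

### Step 2: good points

For $x\in\Omega$, put $P^+_t=P^t(T^nx)$ and $P^-_t=P^t(T^{-t}x)$. Call $x$ *good* if the following hold.

- **(G1)** $e^{-\eta t}\le\|P^\pm_t\|\le e^{\eta t}$ and $\det P_t^\pm\le\Lambda^{-t}e^{\eta t}$ for all $t\ge0$.
- **(G2)** The word $1^m$ does not occur in the $2n^2$ positions on either side of $x_{-1}\dots x_n$.
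- **(G3)** $T^sx\notin\Omega$ for $0<|s|\le4N$.

Given $\Omega$, (G2) fails with probability at most $4n^2p^m\to0$, and (G3) fails with probability at most $8Np^n\le0.08$.

For (G1), note that the exponents of $P$ are distinct, since their sum is a negative constant. Let $\psi$ be the log-expansion of $P$ on its top Oseledets line. Then $\psi\le\log^+\|P\|$, $\int\psi\,d\mu\to0$ and $\int\log^+\|P\|\,d\mu\to\frac p2\log\Lambda$. So the nonnegative function
$$\chi=\max(-\psi,0)+\log^+\|P\|+\log(\Lambda a(x_0))$$
has integral at most $3p\log\Lambda$.

The bounds in (G1) hold for all the products $P^t(y)$ as soon as all forward averages of $\chi$ at $y$ are at most $\eta$. By the maximal ergodic inequality, this fails with probability at most $1/200$.

On $\{y_0=0\}$, the products $P^t(y)$ depend only on $y_1,y_2,\dots$. By independence, the bounds for $P^+_t$ therefore fail with probability less than $1/100$ given $\Omega$. The same argument applies to $P_t^-$. Hence
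$$\mu(\text{good})\ge\tfrac12\mu(\Omega)\ge p^n/5,\qquad N\mu(\text{good})\ge1/600. \tag{6.1}$$

At a good point, consider the most expanded directions of $P_t^+$ and of $(P_t^-)^{\mathsf T}$. By (G1), the ratio of the two singular values is at most $\theta^t$. Passing from $t$ to $t+1$ multiplies on the left by a bounded matrix with bounded inverse, so these directions turn by at most $C\theta^t$.

By (G1) and (G2), both directions are the first axis for $1\le t\le n^2$. They are therefore spanned by vectors $(1,\phi^\pm_t)$, where
$$\phi^\pm_t=0\ \text{ for }t\le n^2,\qquad|\phi^\pm_t-\phi^\pm_{t-1}|\le C\theta^t. \tag{6.2}$$

### Step 3: a factorization

Let $\mathcal W$ be the space of families $f=(f_{ij})_{0\le i,j\le N+m}$, where $f_{ij}:\Omega\to\mathbb R$ depends only on the coordinates in $[-1-i,\,n+j]$. Give it the norm
$$\|f\|=\sum_{i,j}\omega^{i+j}\|f_{ij}\|_\infty.$$
Define a product by assigning $f_{ij}g_{kl}$ to the index $(\max(i,k),\max(j,l))$.

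This makes $\mathcal W$ a commutative unital Banach algebra, and each evaluation $f(x)=\sum_{i,j} f_{ij}(x)$ is multiplicative. The families supported on $j\ge i$ form a unital subalgebra $\mathcal W^+$. Those supported on $i\ge j$ form a unital subalgebra $\mathcal W^-$.

On good points, the increment $\phi^+_t-\phi^+_{t-1}$ depends only on the coordinates allowed at index $(0,t+m)$. Extend it by zero to those cylinders in these coordinates that contain no good point. Treat $\phi_t^--\phi^-_{t-1}$ in the same way at index $(t+m,0)$. By (6.2), on good points the functions $\phi^\pm_N$ are represented by elements of $\mathcal W$ of norm at most $C\omega^m(\theta\omega)^{n^2}$.

Consider the element
$$\Phi=-\kappa^{-2}b^{-n}\,(1,\phi_N^+)\,\Gamma\,(1,\phi_N^-)^{\mathsf T}=1+c_1\phi_N^++c_2\phi_N^-+c_3\phi_N^+\phi_N^-.$$
Here $|c_i|\le e^{Cn}$. Since $\theta\omega<1$, we get $\|\Phi-1\|\le1/2$, and so $\|\log\Phi\|\le\log2$.

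Split $\log\Phi$ into its parts with $j\ge i$ and with $j<i$, and exponentiate each part. This gives
$$\Phi=fg,\qquad f\in\mathcal W^+,\quad g\in\mathcal W^-,\quad\|f\|,\|g\|\le2.$$
Thus, at every good point,
$$(1,\phi_N^+)\,\big(\Gamma+\kappa^2b^nf(x)g(x)\,e_1e_1^{\mathsf T}\big)\,(1,\phi_N^-)^{\mathsf T}=0. \tag{6.3}$$

### Step 4: the perturbation

We realize each term of $f$ and $g$ near the midpoint of the interval on which it depends. Identify $\mathbb R^2$ with the span of $e_1,e_2$ in $\mathbb R^3$. For $x\in\Omega$ and $t=\lfloor|j-i|/2\rfloor$, define a column and a row by
$$X_{ij}(T^{n+t}x)=\kappa f_{ij}(x)\,b^{-t}P^+_te_1\qquad\text{if }\|P_t^+\|\le e^{\eta t},$$
$$Y_{ij}(T^{-1-t}x)=\kappa g_{ij}(x)\,b^{-t}e_1^{\mathsf T}P^-_t\qquad\text{if }\|P_t^-\|\le e^{\eta t}.$$
Set them equal to zero at all other points.

Since $f\in\mathcal W^+$, the function $X_{ij}$ depends only on coordinates within distance $(i+j)/2+2n$ of the origin. Its sup norm is at most $\kappa e^{2\eta(i+j)}\|f_{ij}\|_\infty$. Hence
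$$\|X_{ij}\|_\vartheta\le3\kappa\vartheta^{-2n}\omega^{i+j}\|f_{ij}\|_\infty.$$
The same holds for $Y_{ij}$ and $g_{ij}$. So $X=\sum X_{ij}$ and $Y=\sum Y_{ij}$ have $\vartheta$-norm at most $6\vartheta^n$. Define
$$B_n=B=(I+e_3Y)\,(P\oplus b)\,(I+Xe_3^{\mathsf T}).$$
This cocycle is locally constant, and $\|B_n-A\|_\vartheta\to0$.

### Step 5: the loss of growth

Let $x$ be good. By (G3), only the visit to $\Omega$ at time $0$ contributes to $X$ and $Y$ during the time interval $[-N,\,n+N)$. We have
$$(I+b^{-t}P_t^+e_1e_3^{\mathsf T})(P_t^+\oplus b^t)=(P_t^+\oplus b^t)(I+e_1e_3^{\mathsf T}),$$
$$(P_t^-\oplus b^t)(I+b^{-t}e_3e_1^{\mathsf T}P_t^-)=(I+e_3e_1^{\mathsf T})(P_t^-\oplus b^t),$$
and the same identities hold with any scalar coefficient on the shears. So all the shears can be moved to the ends of the central word, where their coefficients add. This gives
$$B^{2N+n}(T^{-N}x)=(P_N^+\oplus b^N)\,\tilde\Gamma\,(P_N^-\oplus b^N),$$
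where
$$\tilde\Gamma=\big(I+\kappa f(x)e_1e_3^{\mathsf T}\big)(\Gamma\oplus b^n)\big(I+\kappa g(x)e_3e_1^{\mathsf T}\big).$$
The upper left $2\times2$ block of $\tilde\Gamma$ is the matrix in (6.3).

Write each $P_N^\pm\oplus b^N$ as the leading rank-one term of the singular value decomposition of $P^\pm_N$, plus a remainder. By (G1), the leading terms have norm at most $e^{\eta N}$. The remainders have norm at most $\max(b^N,\Lambda^{-N}e^{2\eta N})=b^N$.

By (6.3), the product containing both leading terms vanishes. Since $N$ is exponential in $n$,
$$\|B^{2N+n}(T^{-N}x)\|\le3e^{Cn}e^{\eta N}b^N\le e^{-\eta N}.$$

By (G3), the time intervals attached to different good points of an orbit are disjoint. Outside these intervals, bound $\log\|B\|$ by $\log^+\|B\|$. Birkhoff's theorem and (6.1) then give
$$L_1(B_n)\le-\eta N\mu(\text{good})+\int\log^+\|B_n\|\,d\mu\le-\frac\eta{600}+\frac p2\log\Lambda+o(1).$$
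Therefore $\limsup_n L_1(B_n)\le-\eta/1200<0=L_1(A)$.

For $d>3$, append to $A$ and to every $B_n$ the same $d-3$ distinct constant diagonal entries from $(b,1)$. ∎
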